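\documentclass{article}

\usepackage{amssymb,amsthm,amsmath}
\usepackage[english]{babel}
\usepackage{cite}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tS}{\widetilde{S}}
\newcommand{\tSig}{\widetilde{\Sigma}}

\begin{document}

\title{Existence of minimal homeomorphisms on surfaces of finite type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper we determine which surfaces of finite type carry a homeomorphism all of whose orbits are dense. We show that a closed surface with a nonempty finite set removed does so if and only if it is orientable of genus at least one or nonorientable of genus at least four. The new cases are the Klein bottle and the connected sum of three projective planes, to which we extend the theorem of Le Calvez and Yoccoz on the punctured sphere. In particular, the Klein bottle has minimal homeomorphisms but loses them when it is punctured. The proof uses the absence of orbits homoclinic to the set of punctures to show that orbits cannot cross each other in the universal cover. We also obtain some consequences for the compact invariant sets of arbitrary homeomorphisms of these two closed surfaces.
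\end{abstract}

\noindent\textit{2020 MSC:} 37E30, 37B05, 37E35

\section{Introduction}

In this paper we deal with the existence of minimal homeomorphisms on surfaces. A homeomorphism $f$ is \emph{minimal} if every full orbit $\{f^n(x)\mid n\in\Z\}$ is dense. Surfaces are connected and, unless otherwise stated, have no boundary. A surface has \emph{finite type} if it is of the form $S=M-E$, where $M$ is a closed surface and $E$ is a finite set, the set of \emph{punctures}. The genus of $S$ is that of $M$, and $N_g$ denotes the connected sum of $g$ projective planes.

The closed surfaces which admit minimal homeomorphisms are the torus and the Klein bottle $N_2$ \cite{Fuller,Ellis,Parry}. The noncompact case goes back to Ulam's Problem 115 in the Scottish Book \cite{Scottish}. The plane is excluded by Brouwer's translation theorem, the sphere with three or more punctures was excluded by Handel \cite{Handel}, and the sphere with any finite number of punctures by Le Calvez and Yoccoz \cite{LY}. Franks \cite{Franks} gave another proof based on the Conley index. The question for the other punctured surfaces is raised by Pries \cite{Pries}, who gives orientable examples of genus one and two. For \emph{flows} on surfaces of finite genus the answer is known, by the work of Beni\`ere \cite{Beniere} and of Esp\'in Buend\'ia, Peralta-Salas and Soler L\'opez \cite{EPS}.

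Since a minimal flow provides minimal homeomorphisms, and the projective plane is covered by the sphere, these results leave undecided the punctured surfaces $N_2-E$ and $N_3-E$. They have no minimal flows, but neither has the closed Klein bottle. Besides, their orientable double covers do have minimal homeomorphisms, so the question cannot be settled just by passing to that cover. We prove that they have none. This completes the classification, which is our main result, Theorem~\ref{main}: \emph{a noncompact surface of finite type admits a minimal homeomorphism if and only if it is orientable of genus at least one or nonorientable of genus at least four.}

The argument is distributed in the following way. In Section~\ref{sec:covers} we collect some properties of minimal homeomorphisms and pass to a lift which commutes with the deck transformations. In Section~\ref{sec:height} we prove Proposition~\ref{height}, which provides a function on the universal cover that increases along orbits up to a bounded error, and we use it to attach a geodesic to almost every orbit in the sense of Baire. Section~\ref{sec:class} contains the central step, Proposition~\ref{nocross}, according to which these geodesics never cross, and the proof of Theorem~\ref{main}. In Section~\ref{sec:appl} we apply the classification to homeomorphisms of closed surfaces.

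We shall need four known results. The first one is used only for the plane and the open annulus.

\begin{theorem}[Le Calvez and Yoccoz \cite{LY}]\label{LY}
The complement of a finite subset of the sphere admits no minimal homeomorphism.
\end{theorem}

\begin{theorem}[Le Calvez {\cite[Theorem~1.3]{LC22}}]\label{LCper}
Let $f$ be an orientation preserving homeomorphism without wandering points of a closed orientable surface of genus at least two. If the periods of its periodic points are bounded, there is $q\geq1$ such that $f^q$ fixes all these points and is isotopic to the identity relative to its fixed point set.
\end{theorem}

A path is \emph{positively transverse} to an oriented topological foliation of an oriented surface if it locally crosses the leaves from right to left.

\begin{theorem}[Le Calvez \cite{LC05}]\label{LCfol}
Consider an isotopy of an oriented surface which starts at the identity. Lift it to an isotopy of the universal cover from the identity to a homeomorphism $F$. If $F$ has no fixed points, the surface carries a nonsingular oriented topological foliation such that every point $x$ of the universal cover is joined to $F(x)$ by a path positively transverse to the lifted foliation.
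\end{theorem}

\begin{theorem}[\cite{Beniere}, {\cite[Theorem~A]{EPS}}]\label{flows}
A noncompact surface of finite genus which is orientable of genus at least one, or nonorientable of genus at least four, carries a real analytic flow all of whose orbits are dense.
\end{theorem}

We also use geodesic laminations on compact hyperbolic surfaces with geodesic boundary, for which we refer to \cite{CEG}. A lamination is \emph{minimal} if all its leaves are dense in it. We recall that the tangent line field of a geodesic lamination is Lipschitz and that the limit set of any half-leaf is a minimal lamination. In the nonorientable case both facts follow by passing to the orientable double cover. For flows on surfaces our reference is \cite{ABZ}. We need the classical fact that a recurrent orbit which is neither fixed nor periodic meets a simple closed curve transverse to the flow, whether or not the surface is orientable \cite[Chapter~2]{ABZ}.

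\section{Minimal homeomorphisms and covering spaces}\label{sec:covers}

In this section we see how minimality behaves under iteration and coverings, and we choose a convenient lift to the universal cover. We begin with a standard observation.

\begin{lemma}\label{index}
Suppose that a group $\mathcal G$ of homeomorphisms of a surface $X$ has all its orbits dense. Then so has every subgroup $\mathcal G_0$ of finite index. In particular, the nonzero iterates of a minimal homeomorphism, and its lifts to connected finite regular covers, are minimal.
\end{lemma}

\begin{proof}
We may assume that $\mathcal G_0$ is normal. Let $g_1,\ldots,g_k$ be coset representatives and $Q$ a compact set with nonempty interior. Every orbit of $\mathcal G_0$ meets the compact set $\bigcup_i g_i^{-1}Q$. Hence, by Zorn's lemma, there is a minimal nonempty closed $\mathcal G_0$-invariant set $A$. The sets $g_iA$ are minimal as well, so any two of them are equal or disjoint. Their union is closed and $\mathcal G$-invariant, so it is $X$. Since $X$ is connected, $A=X$.

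For the statement about covers, take as $\mathcal G$ the group generated by the lift and the deck transformations.
\end{proof}

A homeomorphism of $S=M-E$ extends to $M$. If it is minimal, $E$ is an isolated invariant set of the extension. The next result says that, moreover, no orbit in $S$ tends to $E$ in both directions.

\begin{lemma}\label{halves}
Let $f$ be a minimal homeomorphism of a surface $S$. Then
\begin{enumerate}
\item[a)] each half-orbit is dense or eventually leaves every compact subset of $S$,
\item[b)] at least one of the two half-orbits of each point is dense, and
\item[c)] given nonempty open sets $V,V'$, there is $n\geq1$ with $f^n(V)\cap V'\neq\emptyset$. The points whose two half-orbits are dense form a residual set.
\end{enumerate}
\end{lemma}

\begin{proof}
The limit set in $S$ of a half-orbit is closed and invariant, so it is $S$ or empty. This proves a). If both limit sets of a point were empty, its orbit would be closed and countable, hence not dense. This proves b). A half-orbit whose limit set is $S$ visits both $V$ and $V'$ infinitely often, which gives the first part of c). The second part follows from Baire's theorem.
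\end{proof}

From now on, up to and including Proposition~\ref{lamination}, $f$ is a minimal homeomorphism of $S=M-E$, where $E\neq\emptyset$ and $\chi(S)<0$. We identify $S$ with the interior of a compact hyperbolic surface $\Sigma$ with geodesic boundary. The universal cover $\tSig$ is a closed convex subset of the hyperbolic plane, and its interior $\tS$ is the universal cover of $S$. The deck group $G$ is free of rank at least two. Its limit set $L$ is a Cantor set in the circle at infinity, and no point of $L$ is fixed by all of $G$. We do not assume that $f$ extends to $\partial\Sigma$.

\begin{proposition}\label{lift}
There are a normal subgroup $G'\subset G$ of finite index, an integer $q\geq 1$ and a lift $F:\tS\to\tS$ of $f^q$ such that $S'=\tS/G'$ is orientable, $F$ is obtained by lifting an isotopy of $S'$ which starts at the identity, and $F$ commutes with every element of $G$.
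\end{proposition}

\begin{proof}
The group $G$ is finitely generated and residually finite. Hence it has a characteristic subgroup $G'$ of finite index $d$, consisting of orientation preserving elements, such that each boundary loop of $\Sigma$ has order greater than $|E|$ in $G/G'$. Write $S'=M'-E'$ with $M'$ closed. Each puncture of $S$ is covered by fewer than $d/|E|$ punctures of $S'$, so
\[
\chi(M')=d\,\chi(S)+|E'|<0 .
\]
Since $G'$ is characteristic, $f$ lifts to a homeomorphism $f'$ of $S'$, which extends to $M'$. The square of $f'$ preserves the orientation and is minimal on $S'$ by Lemma~\ref{index}. Its set of periodic points is thus $E'$, and it has no wandering points by Lemma~\ref{halves}. By Theorem~\ref{LCper}, some iterate $(f')^q$ is isotopic to the identity relative to $E'$.

Restricting the isotopy to $S'$ and lifting it, we get a lift $F$ of $f^q$ which commutes with $G'$. If $g\in G$, then $FgF^{-1}\in G$ and $(FgF^{-1})^d=g^d$, because $g^d\in G'$. Roots are unique in a free group, so $FgF^{-1}=g$.
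\end{proof}

We replace $f$ by $f^q$, which is still minimal. By Lemma~\ref{index}, the homeomorphism of $S'$ induced by $F$ is minimal too. Let $D^+$ and $D^-$ be the sets of points of $\tS$ whose projection to $S$ has a dense forward, respectively backward, half-orbit, and let $D=D^+\cap D^-$. These sets are invariant under $F$ and $G$. By Lemma~\ref{halves}, $D$ is dense and
\begin{equation}\label{cover}
D^+\cup D^-=\tS .
\end{equation}

\begin{lemma}\label{returns}
Let $H$ be $G$ or $G'$, and let $V\subset\tS$ be a nonempty open set. Then $H$ is generated by
\[
R_H(V)=\{g\in H\mid F^n(V)\cap gV\neq\emptyset\text{ for some }n\in\Z\}.
\]
\end{lemma}

\begin{proof}
Let $H_0$ be the subgroup generated by $R_H(V)$, and let $O$ be the union of the sets $gF^n(V)$ with $g\in H_0$ and $n\in\Z$. If $k\in H$ and $kO$ meets $O$, then $k\in H_0$. Thus the translates of $O$ corresponding to different cosets of $H_0$ are disjoint nonempty open sets. They cover $\tS$ by minimality. Since $\tS$ is connected, there is only one coset.
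\end{proof}

\section{Height functions and asymptotic directions}\label{sec:height}

The purpose of this section is to associate a geodesic to each point of $D$. For flows this is the classical method of asymptotic directions \cite{ABZ}. For homeomorphisms, tracking geodesics are constructed in \cite{GGL} for typical points of invariant measures with positive speed. In our situation all the invariant probability measures may be supported on $E$, so we proceed in a different way.

Choose $\varepsilon_0>0$ such that the closed $\varepsilon_0$-neighborhoods of the boundary geodesics of $\tSig$ are pairwise disjoint. Since $f$ is a proper map, there is $0<\varepsilon<\varepsilon_0/2$ such that $f$ sends the points of $S$ at distance at most $\varepsilon$ from $\partial\Sigma$ to points at distance less than $\varepsilon_0$ from it. Put
\[
K=\{x\in\tS\mid d(x,\partial\tSig)>\varepsilon\}.
\]
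This set is open and $G$-invariant, and its projection is relatively compact in $S$. Since $F$ commutes with $G$, each iterate of $F$ moves the points of $K$ a bounded distance.

The set $\tS-K$ is a union of \emph{strips}, one along each boundary geodesic $\beta$. The image under $F$ of the strip of $\beta$ is connected, so it lies in the $\varepsilon_0$-neighborhood of a single boundary geodesic. This geodesic is preserved by the stabilizer of $\beta$, so it is $\beta$. Therefore an orbit of $F$ cannot pass from one strip to another without visiting $K$.

The next result is close to the existence of sections proved in \cite{LS}. The use of null-homologous families of transverse loops in its proof goes back to \cite{LC05}.

\begin{proposition}\label{height}
There are a Lipschitz function $h:\tSig\to\R$ and a constant $C\geq0$ such that
\begin{enumerate}
\item[i)] $h\circ g-h$ is constant for each $g\in G$,
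\item[ii)] $h(F^n(x))\geq h(x)-C$ whenever $n\geq0$ and $x,F^n(x)\in K$, and
\item[iii)] if $x\in D^\pm$, then $h(F^n(x))\to\pm\infty$ as $n\to\pm\infty$ through the times at which $F^n(x)\in K$.
\end{enumerate}
\end{proposition}

\begin{proof}
The map $F$ has no fixed points, so Theorem~\ref{LCfol} provides a foliation of $S'$. For $x,y\in\tS$ write $x\prec y$ if there is a nonconstant path from $x$ to $y$ positively transverse to the lifted foliation. This relation is transitive and $G'$-invariant, and $x\prec F(x)$ for all $x$. It is open in $\tS\times\tS$, since the endpoints of a transverse path can be moved inside flow boxes. Applying Lemma~\ref{halves}~c) in $S'$ to the projections of the nonempty open sets $\{z\mid x\prec z\}$ and $\{z\mid z\prec y\}$, we obtain that
\begin{equation}\label{connect}
\text{for all }x,y\in\tS\text{ there is }g\in G'\text{ such that }x\prec gy .
\end{equation}
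In particular, a positively transverse loop passes through every point of $S'$.

\medskip
\emph{Step 1. There is a nonzero homomorphism $u:G'\to\R$ such that $u(g)\geq0$ whenever $x\prec gx$ for some $x$.}

Let $P\subset H_1(S';\R)$ be the convex cone generated by the classes of positively transverse loops. A proper convex cone in a finite dimensional space lies in a closed half-space, so it suffices to show that $P\neq H_1(S';\R)$. Suppose that equality holds. If $\gamma$ is a positively transverse loop, $-[\gamma]$ is a nonnegative combination of linearly independent classes of such loops, and the coefficients are rational. Hence $\gamma$ belongs to a finite family $\Gamma$ of positively transverse loops, possibly with repetitions, whose total homology class is zero.

Let $\phi:\R\to S'$ parametrize a leaf, periodically if the leaf is compact. All the crossings of $\phi$ with positively transverse loops have the same sign. If $\phi$ is a proper map, choose $\Gamma$ through a point of $\phi$. The intersection number of $\Gamma$ with the proper line $\phi$ is then nonzero, which is impossible.

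Otherwise there are $t_k$ with $|t_k|\to\infty$ such that $\phi(t_k)$ converges to a point $p$. Choose $\Gamma$ through $p$. In a flow box around $p$, take a point of the plaque of $p$ which is not on $\Gamma$, and a small disk $\Delta$ around it disjoint from $\Gamma$. Every plaque close enough to that of $p$ meets both $\Delta$ and $\Gamma$, and $\phi$ runs along such plaques infinitely many times. Thus some segment of $\phi$ has its endpoints in $\Delta$ and meets $\Gamma$. Closing it inside $\Delta$, we get a loop whose intersection number with $\Gamma$ is nonzero. This is again impossible.

\medskip
Represent $u$ by a smooth closed $1$-form on the compact surface $\tSig/G'$, and let $h_0$ be a primitive of its lift. Then $h_0$ is Lipschitz and $h_0\circ g=h_0+u(g)$ for $g\in G'$.

\medskip
\emph{Step 2. The function $h_0$ satisfies} ii).

Let $Q\subset\tS$ be a compact set with $K\subset G'Q$. Since $\prec$ is open, finitely many elements of $G'$ suffice to realize \eqref{connect} for all pairs of points of $Q$. By equivariance there is $C_0\geq0$ such that, for all $x,y\in K$, some $g\in G'$ satisfies
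\[
y\prec gx\quad\text{and}\quad h_0(gx)\leq h_0(y)+C_0 .
\]
If $y=F^n(x)$ with $n\geq0$, then $x\prec gx$. Hence $h_0(x)\leq h_0(gx)\leq h_0(y)+C_0$.

\medskip
\emph{Step 3. The function $h_0$ satisfies} iii).

Choose a small open disk $V\subset K$, disjoint from its other translates, such that $x\prec F(y)$ for all $x,y\in V$. Suppose that $y\in V$ and $F^n(y)\in gV$, with $n\geq1$ and $g\in G'$. Then $x=g^{-1}F^n(y)$ satisfies $x\prec gx$, so $u(g)\geq0$. By Lemma~\ref{returns} these elements $g$ generate $G'$. Since $u\neq0$, there are $g_0\in G'$ and $n_0\geq1$ such that $u(g_0)>0$ and the open set $V_0=V\cap F^{-n_0}(g_0V)$ is nonempty.

Let $x\in D^+$, and let $k_1V,k_2V,\ldots$, with $k_j\in G'$, be the translates of $V$ which its forward orbit visits, in order. The sequence $u(k_j)$ is nondecreasing. By Lemma~\ref{halves}~a) the projection of this half-orbit to $S'$ is dense, so it visits $G'V_0$ infinitely often. Each such visit is followed by an increase of $u(g_0)$. Hence $u(k_j)\to+\infty$, and $h_0$ tends to $+\infty$ along the visits to $G'V$. By Step~2 the same holds along all the visits to $K$. The case of $D^-$ is symmetric.

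\medskip
Finally, let $h=\sum_r h_0\circ r$, where $r$ runs over a set of coset representatives of $G'$ in $G$. Right multiplication by $g\in G$ permutes the cosets, which gives i). Each $r$ commutes with $F$ and preserves $K$ and $D^\pm$, so each summand satisfies ii) and iii), and so does $h$.
\end{proof}

\begin{definition}
A path $\pi$ in $\tSig$ is \emph{$c$-increasing} if $h(\pi(t'))\geq h(\pi(t))-c$ whenever $t\leq t'$.
\end{definition}

\begin{lemma}\label{paths}
There is a constant $C_1$ such that, for every $x\in\tS$, the consecutive visits of the orbit of $x$ to $K$ can be joined by paths in $K$ whose concatenation $\pi_x$ is $C_1$-increasing.
\end{lemma}

\begin{proof}
All the constants in this proof are independent of $x$. Let $a,b$ be consecutive visits. If $b=F(a)$, the geodesic segment $[a,b]$ has bounded length. Otherwise the intermediate iterates lie in the strip of a single boundary geodesic $\beta$. Then $a$ and $b$ are at bounded distance from $\beta$ and, by convexity, so is all of $[a,b]$. By Proposition~\ref{height}~i), $h|\beta$ differs by a bounded amount from an affine function of arc length. Besides, the orthogonal projection onto $\beta$ is monotone along $[a,b]$.

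In both cases, then, $h|[a,b]$ differs by a bounded amount from a monotone function. Since $h(b)\geq h(a)-C$, the segment is $c$-increasing for a uniform $c$.

Let $r$ be the map which pushes each point at distance less than $2\varepsilon$ from $\partial\tSig$ perpendicularly to distance $2\varepsilon$, and fixes the other points. The concatenation of $[a,r(a)]$, $r([a,b])$ and $[r(b),b]$ lies in $K$. As $h$ is Lipschitz, it is $c'$-increasing for a uniform $c'$. By Proposition~\ref{height}~ii), the concatenation of all these paths is $(C+2c')$-increasing.
\end{proof}

Choose disjoint geodesic arcs orthogonal to $\partial\Sigma$ which cut $\Sigma$ into a disk, and call their lifts \emph{walls}. The walls have bounded length, and they cut $\tSig$ into congruent compact convex tiles. The dual graph is a locally finite tree whose space of ends is $L$. Hence a path which eventually leaves every compact subset of $\tSig$ converges to a point of $L$, and the sides of the walls provide a neighborhood basis of each point of $L$.

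If $x\in D^\pm$, then $h$ tends to $\pm\infty$ along the corresponding end of $\pi_x$. This end therefore converges to a point $\xi^\pm(x)\in L$. Since this point is the limit of the visits of the half-orbit to $K$, we have
\begin{equation}\label{equiv}
\xi^\pm(gF^n(x))=g\,\xi^\pm(x)\qquad(g\in G,\ n\in\Z).
\end{equation}

\begin{lemma}\label{ends}
The map $\xi^+$ has the following properties, and $\xi^-$ has the analogous ones.
\begin{enumerate}
\item[a)] Let $x\in D^+$ and let $A$ be a neighborhood of $\xi^+(x)$ in $L$. There is an open set $O\subset\tS$ with $\xi^+(O\cap D^+)\subset A$ which contains a path starting at $x$ and converging to $\xi^+(x)$. In particular, $\xi^+$ is continuous.
\item[b)] $\xi^+$ is not constant on any nonempty relatively open subset of $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a wall $\tau$ and an open side $W$ of it whose points at infinity include $\xi^+(x)$ and lie in $A$. Let
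\[
O_0=\{y\in W\cap K\mid h(y)>\max\nolimits_\tau h+C_1\}.
\]
If $y\in O_0\cap D^+$, the part of $\pi_y$ which follows $y$ cannot meet $\tau$, so $\xi^+(y)\in A$. For some $n$, the part of $\pi_x$ which starts at the visit $F^n(x)$ lies in $O_0$. Its image under $F^{-n}$ starts at $x$, and it still converges to $\xi^+(x)$ because $F^{-n}$ moves the points of $K$ a bounded distance. Thus $O=F^{-n}(O_0)$ satisfies a).

Suppose that $\xi^+$ has the constant value $\xi$ on $V\cap D$, where $V$ is open and nonempty. Given $g\in R_G(V)$, the density of $D$ provides $y\in V\cap D$ and $n\in\Z$ with $g^{-1}F^n(y)\in V$. By \eqref{equiv}, $g$ fixes $\xi$. Then all of $G$ fixes $\xi$ by Lemma~\ref{returns}, which is false. This proves b).
\end{proof}

\begin{lemma}\label{geodesic}
If $x\in D$, then $\xi^-(x)\neq\xi^+(x)$. The oriented geodesic $\ell(x)\subset\tSig$ from $\xi^-(x)$ to $\xi^+(x)$ is $C_2$-increasing, for a constant $C_2$ independent of $x$, and $h$ is unbounded on it.
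\end{lemma}

\begin{proof}
If the two ends of $\pi_x$ converged to the same point, both would cross a sequence of walls converging to it. The oscillation of $h$ on the walls is bounded, whereas $h$ tends to $+\infty$ along one end and to $-\infty$ along the other. Hence $\xi^-(x)\neq\xi^+(x)$.

Let $(\tau_j)_{j\in\Z}$ be the walls which separate these two points, in their natural order. The geodesic $\ell(x)$ meets them at points $a_j$, and $d(a_j,a_{j+1})$ is bounded. The first time $t_j$ at which $\pi_x$ meets $\tau_j$ increases with $j$ and tends to $\pm\infty$ as $j\to\pm\infty$. Since $|h(a_j)-h(\pi_x(t_j))|$ is uniformly bounded, the result follows from Lemma~\ref{paths}.
\end{proof}

\section{Laminations and the classification}\label{sec:class}

In this section we show that the geodesics $\ell(x)$ define a lamination which cannot exist when the genus is too small. That crossing trajectories create new orbits is the principle behind the forcing theory of Le Calvez and Tal \cite{LT}. In our setting a crossing can be excluded directly from \eqref{cover}.

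\begin{proposition}\label{nocross}
If $x,y\in D$, the geodesics $\ell(x)$ and $\ell(y)$ do not cross transversally.
\end{proposition}

\begin{proof}
Suppose that they do. Crossing is an open condition and, by Lemma~\ref{ends}, the fibers of $\xi^\pm$ are closed and nowhere dense in $D$. Hence we can choose $x_1,x_2\in D$ near $x$ and $x_3,x_4\in D$ near $y$ such that $\ell(x_i)$ crosses $\ell(x_j)$ whenever $i\leq2<j$, the four points $\xi^+(x_i)$ are distinct, and the four points $\xi^-(x_i)$ are distinct.

For each sign, choose a partition of $L$ into open and closed sets $A_1^\pm,\ldots,A_4^\pm$ with $\xi^\pm(x_i)\in A_i^\pm$. Let $O_i^\pm$ be the union of all the open sets $O\subset\tS$ such that $\xi^\pm(O\cap D^\pm)\subset A_i^\pm$. For a fixed sign these four sets are disjoint, because $D^\pm$ is dense. Their union $O^\pm$ contains $D^\pm$ by Lemma~\ref{ends}. Therefore \eqref{cover} gives
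\[
\tS=O^+\cup O^-.
\]
Consider the bipartite graph $\mathcal N$ whose vertices are the components of $O^+$ and those of $O^-$, and whose edges are the components of $O^+\cap O^-$. Since $H_1(\tS)=0$, the Mayer--Vietoris sequence shows that
\[
H_0(O^+\cap O^-)\longrightarrow H_0(O^+)\oplus H_0(O^-)
\]
is injective. This is the boundary map of $\mathcal N$, so $\mathcal N$ has no cycles.

Let $P_i^\pm$ be the component of $O^\pm$ which contains $x_i$. It lies in $O_i^\pm$, so we have eight different vertices. The point $x_i$ determines an edge $e_i$ from $P_i^-$ to $P_i^+$. By Lemma~\ref{ends}~a), the set $P_i^-\cup P_i^+$ contains a path which runs from $\xi^-(x_i)$ to $\xi^+(x_i)$. If $i\leq2<j$, the endpoints of the $i$-th and the $j$-th paths are linked in the circle at infinity, so these paths meet. Hence $P_i^+$ meets $P_j^-$, or $P_i^-$ meets $P_j^+$. In either case an edge of $\mathcal N$ joins an endpoint of $e_i$ to an endpoint of $e_j$. Going around the disjoint edges $e_1,e_3,e_2,e_4$ in this order produces a cycle in $\mathcal N$, which is a contradiction.
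\end{proof}

\begin{proposition}\label{lamination}
The surface $S$ contains a compact minimal geodesic lamination $\Lambda$ such that
\begin{enumerate}
\item[i)] $\Lambda$ is not a closed geodesic,
\item[ii)] the leaves of $\Lambda$ can be oriented continuously, and
\item[iii)] $\pi_1(Y)\to\pi_1(S)$ is surjective for every connected open neighborhood $Y$ of $\Lambda$ in $S$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $x\in D$, and let $\mathcal L$ be the closure of $\{g\ell(x)\mid g\in G\}$ in the space of oriented geodesics. By Proposition~\ref{nocross} no two members of $\mathcal L$ cross. Hence they project onto a geodesic lamination $\Lambda\subset\Sigma$, in which the projection $\lambda$ of $\ell(x)$ is dense. The points $gF^n(x)$ are dense in $\tS$, so \eqref{equiv} and the continuity of $\xi^\pm$ show that $\ell(y)\in\mathcal L$ for all $y\in D$.

It then follows from Lemma~\ref{ends}~b) that $\ell(x)$ is a limit of translates $g\ell(x)$ different from it. Thus $\lambda$ is not closed, and it lies in the limit set of one of its half-leaves. This limit set is minimal and, as $\lambda$ is dense in $\Lambda$, it equals $\Lambda$. In particular $\Lambda$ has no closed leaves, so it is disjoint from $\partial\Sigma$. This proves i).

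By Lemma~\ref{geodesic} and passage to the limit, every member of $\mathcal L$ is $C_2$-increasing. If some geodesic belonged to $\mathcal L$ with both orientations, the oscillation of $h$ on it would be at most $C_2$. The same bound would hold on its translates and, by the minimality of $\Lambda$, on $\ell(x)$. This contradicts Lemma~\ref{geodesic}. Hence $\mathcal L$ gives exactly one orientation to each leaf. The corresponding unit tangent vectors form a compact set which projects bijectively onto $\Lambda$, so the orientation is continuous. This proves ii).

Let $\widetilde Y$ be the component of the preimage of $Y$ which contains $\ell(x)$. By continuity, $x$ has an open neighborhood $V$ such that, for $y\in V\cap D$, the geodesic $\ell(y)$ meets $\widetilde Y$ and is therefore contained in it. Given $g\in R_G(V)$, take $y\in V\cap D$ and $n\in\Z$ with $g^{-1}F^n(y)\in V$. Both $\ell(y)$ and $g^{-1}\ell(y)$ lie in $\widetilde Y$, so $g\widetilde Y=\widetilde Y$. By Lemma~\ref{returns} all of $G$ preserves $\widetilde Y$. This proves iii).
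\end{proof}

The next lemma does not involve $f$. It is a version of classical results on recurrent orbits of flows, due to Markley \cite{Markley} for the Klein bottle and to Guti\'errez \cite{Gutierrez} for $N_3$; see also \cite[Section~5.5]{GG} and \cite{EPS}. We include a proof of the form that we need.

\begin{lemma}\label{genus}
Let $\Lambda\subset S=M-E$ be a compact minimal geodesic lamination satisfying {\rm i)} and {\rm ii)} of Proposition~\ref{lamination}. Then $\chi(M)\leq0$. If, in addition, $\chi(M)\geq-1$, then $\Lambda$ has an orientable neighborhood.
\end{lemma}

\begin{proof}
The unit tangent field of $\Lambda$ extends to a Lipschitz vector field with compact support in $S$. We get a flow on $M$ for which the leaves of $\Lambda$ are recurrent orbits, neither fixed nor periodic. Let $\Gamma$ be an oriented simple closed curve transverse to the flow which meets $\Lambda$. The first return map $T$ of $X=\Lambda\cap\Gamma$ is a minimal homeomorphism without periodic points.

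The curve $\Gamma$ is two-sided. Cut $M$ along it and collapse the two boundary circles to points $p_0$ and $p_1$. The orbit segments from $x\in X$ to $T(x)$ become arcs $\alpha_x$ from $p_0$ to $p_1$ with disjoint interiors. The resulting closed surface $M_1$ is thus connected, and $\chi(M_1)=\chi(M)+2$. Hence $\chi(M)\leq0$.

Assume now that $\chi(M)\geq-1$, so that $M_1$ is a sphere or a projective plane. Write $X=X_+\sqcup X_-$, according as the return map to $\Gamma$ preserves or reverses the orientation near the point. If $X_-=\emptyset$, the orientation of an annulus around $\Gamma$ extends along flow boxes to a neighborhood of $\Lambda$, and we are done. We suppose that $X_-\neq\emptyset$ and find a periodic point of $T$.

Notice that the loop $\alpha_x\cup\alpha_y$ is one-sided in $M_1$ exactly when $x$ and $y$ have different signs. We distinguish two cases.

If $X_+=\emptyset$, the union of any three arcs $\alpha_x$ has an orientable regular neighborhood. It is planar, since $M_1$ contains no handle. It follows that $T$ reverses the cyclic order of $X$.

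If $X_+\neq\emptyset$, choose $x_\pm\in X_\pm$. The loop $\alpha_{x_+}\cup\alpha_{x_-}$ is one-sided, so $M_1$ is a projective plane. Cutting along this loop gives a quadrilateral with vertices $p_0,p_1,p_0,p_1$, whose sides are alternately copies of $\alpha_{x_+}$ and $\alpha_{x_-}$. Every other arc $\alpha_x$ joins two adjacent vertices, so it is parallel to a side, necessarily one with the sign of $x$. Thus the arcs form two bands of parallel arcs. In other words, $X_+$ and $X_-$ are complementary intervals for the cyclic order of $X$, so are their images, and $T$ is increasing on $X_+$ and decreasing on $X_-$.

Let $\mu$ be a $T$-invariant probability measure on $X$. It has full support and no atoms. Integrating $\mu$ along $\Gamma$, we get a monotone surjection $\theta:X\to\R/\Z$. Its fibers have at most two points, and all but countably many have only one. Let $J=\theta(X_-)$, which is the whole circle in the first case and a nondegenerate closed arc in the second. Since $T$ preserves $\mu$, the description above gives $a\in\R/\Z$ and a reflection $\rho$ of the circle, with $\rho(J)=J$, such that
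\[
\theta(T(x))=
\begin{cases}
\theta(x)+a & \text{if } x\in X_+,\\
\rho(\theta(x))+a & \text{if } x\in X_-.
\end{cases}
\]
Discarding countably many points, we can choose $x\in X_-$ which is alone in its fiber and whose orbit avoids $\theta^{-1}(\partial J)$. Let $t=\theta(x)$, and let $n$ be the first return time of $x$ to $X_-$. Then $\rho(t)+ia\notin J$ for $0<i<n$, and $t'=\theta(T^n(x))$ equals $\rho(t)+na$. Now
\[
\rho(t')+ia=t-(n-i)a=\rho\big(\rho(t)+(n-i)a\big).
\]
This point lies outside $J$ for $0<i<n$, and it equals $t$ for $i=n$. Therefore $\theta(T^{2n}(x))=\theta(x)$, so $T^{2n}(x)=x$. This is a contradiction.
\end{proof}

For the existence part of the classification we pass from flows to homeomorphisms. A similar statement appears in \cite{Pries}.

\begin{lemma}\label{time}
Let $\varphi$ be a smooth flow on a surface $S$ all of whose orbits are dense. Then $\varphi_t$ is minimal for Lebesgue almost every $t>0$.
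\end{lemma}

\begin{proof}
Fix $x\in S$. Compact orbit segments are nowhere dense, so there are $t_k$ with $|t_k|\to\infty$ and $\varphi_{t_k}(x)\to x$. The set $Z$ of those $s\in\R$ such that $e^{2\pi i s t_k}\to1$ has measure zero, by dominated convergence and the Riemann--Lebesgue lemma.

Suppose that $\varphi_t$ is not minimal. If $Q$ is a closed disk, every orbit of $\varphi_t$ meets the compact set $\varphi_{[0,t]}(Q)$. Hence $\varphi_t$ has a minimal nonempty closed invariant set $A\neq S$. The sets $\varphi_s(A)$ are pairwise equal or disjoint. They cover $S$, since $\varphi_{[0,t]}(A)$ is closed and invariant under the flow. We may thus assume that $x\in A$. The closed subgroup $\{s\mid\varphi_s(A)=A\}$ is proper and contains $t$, so it equals $(t/m)\Z$ for some integer $m\geq1$.

If $t_k$ accumulates at $s$ modulo $t/m$, then $x\in\varphi_s(A)$, so $s\in(t/m)\Z$. This means that $m/t\in Z$. The numbers $t$ which satisfy this condition for some $m$ form a null set.
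\end{proof}

We can now prove the classification.

\begin{theorem}\label{main}
Let $M$ be a closed surface, $E\subset M$ a nonempty finite set and $S=M-E$. The following conditions are equivalent:
\begin{enumerate}
\item[i)] $S$ admits a minimal homeomorphism.
\item[ii)] $M$ is orientable of genus at least one or nonorientable of genus at least four.
\item[iii)] $S$ admits a real analytic flow all of whose orbits are dense.
\item[iv)] $S$ admits a minimal real analytic diffeomorphism.
\end{enumerate}
In particular, neither the Klein bottle nor $N_3$ admits a minimal homeomorphism after the removal of a nonempty finite set.
\end{theorem}

\begin{proof}
Theorem~\ref{flows} shows that ii) implies iii), Lemma~\ref{time} shows that iii) implies iv), and iv) obviously implies i). Assume i).

If $\chi(S)\geq0$, then $S$ is a plane, an open annulus or an open M\"obius strip. The first two are excluded by Theorem~\ref{LY}. So is the third, because a minimal homeomorphism of it lifts to a minimal homeomorphism of the annulus by Lemma~\ref{index}.

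Hence $\chi(S)<0$, and Proposition~\ref{lamination} provides a lamination $\Lambda$. By Lemma~\ref{genus}, $\chi(M)\leq0$, which is ii) when $M$ is orientable. If $M$ is nonorientable, Proposition~\ref{lamination}~iii) shows that every neighborhood of $\Lambda$ contains an orientation reversing loop. Lemma~\ref{genus} then gives $\chi(M)\leq-2$, that is, the genus of $M$ is at least four.
\end{proof}

\begin{remark}
Together with the known closed case, Theorem~\ref{main} covers all the surfaces of finite type. The finiteness of $E$ was used to apply Theorem~\ref{LCper} and to work with a compact surface $\Sigma$. We do not decide whether the complement of an infinite, compact and totally disconnected subset of $N_2$ or $N_3$ can carry a minimal homeomorphism.
\end{remark}

\section{Applications}\label{sec:appl}

In this section we draw some consequences for arbitrary homeomorphisms of closed surfaces. Cristofaro-Gardiner and Prasad \cite{CP} proved that, for monotone area preserving diffeomorphisms of closed orientable surfaces, the complement of a proper compact invariant set is never minimal. On the Klein bottle we get the same conclusion for every homeomorphism, provided that the invariant set is nonempty and has finitely many components.

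\begin{corollary}\label{complement}
Let $f$ be a homeomorphism of $M=N_2$ or $M=N_3$. Let $B$ be a compact invariant set with finitely many components such that $\emptyset\neq B\neq M$. If $f$ is minimal on $M-B$, then $M=N_3$ and $M-B$ is homeomorphic to a finitely punctured torus.
\end{corollary}

\begin{proof}
Let $W$ be a component of $M-B$. The orbit of a point of $W$ is dense in $M-B$, so there is a least $k\geq1$ with $f^k(W)=W$. The components of $M-B$ are $W,f(W),\ldots,f^{k-1}(W)$, and $f^k$ is minimal on $W$. By duality,
\[
H_1(M-B;\Z_2)\cong\check H^1(M,B;\Z_2).
\]
The latter space is finite dimensional, by the exact sequence of the pair, because $\check H^0(B;\Z_2)$ and $\check H^1(M;\Z_2)$ are. Hence $W$ is a noncompact surface of finite type.

By Theorem~\ref{main}, $W$ is orientable of genus at least one or nonorientable of genus at least four. In either case it contains a punctured torus, which does not embed in the Klein bottle. Hence $M=N_3$. Let $r\geq2$ be the rank of the intersection form on $H_1(W;\Z_2)$. Then $kr\leq\dim H_1(N_3;\Z_2)=3$. Therefore $k=1$, $r=2$, and $W$ is orientable of genus one.
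\end{proof}

\begin{example}
The exception in Corollary~\ref{complement} does occur. The surface $N_3$ contains a one-sided simple closed curve $B$ whose complement is a once-punctured torus. Take on $N_3-B$ the vector field given by Theorem~\ref{flows}, and multiply it by a positive function which decays so fast near $B$ that the product extends smoothly by zero. By Lemma~\ref{time}, almost every time map of the resulting flow fixes $B$ pointwise and is minimal on $N_3-B$. The set $B$ is an isolated invariant continuum without homoclinic orbits.
\end{example}

\begin{corollary}
Let $f$ be a homeomorphism of $N_3$, or a homeomorphism of the Klein bottle with at least one periodic point. Then either $f$ has infinitely many periodic points or it has an orbit which is neither periodic nor dense.
\end{corollary}

\begin{proof}
The set $E$ of periodic points is nonempty. For $N_3$ this follows from Fuller's theorem \cite{Fuller}, since $\chi(N_3)\neq0$. If $E$ were finite and all the other orbits were dense, $f$ would be minimal on the complement of $E$, contradicting Theorem~\ref{main}.
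\end{proof}

\begin{thebibliography}{99}

\bibitem{ABZ} S.~Kh. Aranson, G.~R. Belitsky and E.~V. Zhuzhoma, \emph{Introduction to the qualitative theory of dynamical systems on surfaces}, Transl. Math. Monogr. 153, Amer. Math. Soc., 1996.

\bibitem{Beniere} J.-C. Beni\`ere, \emph{Feuilletages minimaux sur les surfaces non compactes}, Ph.D. thesis, Universit\'e Claude Bernard, Lyon, 1998.

\bibitem{CEG} R.~D. Canary, D.~B.~A. Epstein and P.~Green, \emph{Notes on notes of Thurston}, in: Analytical and geometric aspects of hyperbolic space, London Math. Soc. Lecture Note Ser. 111, Cambridge Univ. Press, 1987, 3--92.

\bibitem{CP} D.~Cristofaro-Gardiner and R.~Prasad, \emph{Low-action holomorphic curves and invariant sets}, preprint, 2024.

\bibitem{Ellis} R.~Ellis, \emph{The construction of minimal discrete flows}, Amer. J. Math. \textbf{87} (1965), 564--574.

\bibitem{EPS} J.~G. Esp\'in Buend\'ia, D.~Peralta-Salas and G.~Soler L\'opez, \emph{Existence of minimal flows on nonorientable surfaces}, Discrete Contin. Dyn. Syst. \textbf{37} (2017); arXiv:1608.08788.

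\bibitem{Franks} J.~Franks, \emph{The Conley index and non-existence of minimal homeomorphisms}, Illinois J. Math. \textbf{43} (1999), 457--464.

\bibitem{Fuller} F.~B. Fuller, \emph{The existence of periodic points}, Ann. of Math. \textbf{57} (1953), 229--230.

\bibitem{GG} A.~Gabard and D.~Gauld, \emph{Dynamics of non-metric manifolds}, arXiv:1102.5684.

\bibitem{GGL} A.~Garc\'ia-Sassi, P.-A. Guih\'eneuf and P.~Lessa, \emph{Geodesic tracking and the shape of ergodic rotation sets}, preprint, 2023.

\bibitem{Gutierrez} C.~Guti\'errez, \emph{Structural stability for flows on the torus with a cross-cap}, Trans. Amer. Math. Soc. \textbf{241} (1978), 311--320.

\bibitem{Handel} M.~Handel, \emph{There are no minimal homeomorphisms of the multipunctured plane}, Ergodic Theory Dynam. Systems \textbf{12} (1992), 75--83.

\bibitem{LC05} P.~Le Calvez, \emph{Une version feuillet\'ee \'equivariante du th\'eor\`eme de translation de Brouwer}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{102} (2005), 1--98.

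\bibitem{LC22} P.~Le Calvez, \emph{Conservative surface homeomorphisms with finitely many periodic points}, J. Fixed Point Theory Appl. \textbf{24} (2022); arXiv:2008.00306.

\bibitem{LS} P.~Le Calvez and M.~Sambarino, \emph{Homoclinic orbits for area preserving diffeomorphisms of surfaces}, Ergodic Theory Dynam. Systems \textbf{42} (2022).

\bibitem{LT} P.~Le Calvez and F.~A. Tal, \emph{Forcing theory for transverse trajectories of surface homeomorphisms}, Invent. Math. \textbf{212} (2018), 619--729.

\bibitem{LY} P.~Le Calvez and J.-C. Yoccoz, \emph{Un th\'eor\`eme d'indice pour les hom\'eomorphismes du plan au voisinage d'un point fixe}, Ann. of Math. \textbf{146} (1997), 241--293.

\bibitem{Markley} N.~G. Markley, \emph{The Poincar\'e--Bendixson theorem for the Klein bottle}, Trans. Amer. Math. Soc. \textbf{135} (1969), 159--165.

\bibitem{Scottish} R.~D. Mauldin (ed.), \emph{The Scottish Book}, Birkh\"auser, Boston, 1981.

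\bibitem{Parry} W.~Parry, \emph{A note on cocycles in ergodic theory}, Compositio Math. \textbf{28} (1974), 343--350.

\bibitem{Pries} C.~Pries, \emph{A remark to the theorem of Le Calvez and Yoccoz}, arXiv:1605.08873.

\end{thebibliography}

\end{document}
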